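\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\IB}{\mathbb{B}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cEpm}{\mathcal{E}_{p,\sigma}^{m}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

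\title{Random sections are asymptotically optimal:\\ sharp constants for the Gelfand widths of\\ $\ell_p$-balls, $\ell_p$-ellipsoids and Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For $1\le p<2$, the smallest circumradius of a section of codimension $n$ of the unit ball of $\ell_p^m$ was determined up to constant factors by Kashin, Gluskin and Garnaev. We find the constants and show that no subspace beats a random one, up to a factor $1+o(1)$. If $1<p<2$ and $q$ is the conjugate exponent, the minimal radius is asymptotically $(\IE|g|^q)^{1/q}\,m^{1/q}/\sqrt n$, with $g$ standard Gaussian, in the whole range $m^{2/q}\ll n\ll m$. For $p=1$ it is asymptotically $\sqrt{2\log(m/n)/n}$ if $n\ll m\le n^{1+o(1)}$. We prove corresponding results for $L_q$-zonoids and for Schatten classes, including the nuclear norm. For Schatten classes with $1<p<2$ the formula stays exact in a range of proportional codimensions. As applications we obtain two-sided bounds for the Gelfand numbers of all diagonal operators from $\ell_p$ to $\ell_2$, $1<p<2$, and the exact asymptotics of the Kolmogorov widths of a critical Sobolev embedding. The lower bounds come from a maximum principle for the heat flow.
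\end{abstract}

\section{Introduction, motivation and main results}

How thin can a section of given codimension of the unit ball of $\ell_p^m$ be? For $p\ge 2$ coordinate subspaces are optimal and the answer is known exactly \cite[Section 11.11]{Pie80}. For $1\le p<2$ one does much better with random subspaces. This was discovered by Kashin \cite{Ka77}, and the work of Gluskin \cite{G81,G83} and of Garnaev and Gluskin \cite{GG84} shows that random subspaces are optimal up to a constant factor. These theorems govern the widths of Sobolev classes and explain in which sense compressed sensing is optimal \cite{Don06,FPRU10}. They do not tell us whether a carefully designed subspace can gain a constant factor over a random one.

In information-based complexity this is the question of the power of random information. It was studied for ellipsoids in \cite{HKNPU21} and for $\ell_p$-ellipsoids by Hinrichs, Prochno and Sonnleitner \cite{HPS}, whose paper is our starting point. Their conjecture on the radii of \emph{random} sections was recently proved by Gu\'edon, Litvak, Tatarko and Vritsiou \cite{GLTV}. The other half of the comparison concerns \emph{optimal} sections, and the lack of precise knowledge about them for $1\le p<2$ is named in \cite{HPS} as an obstacle. As far as we know, not even for the $\ell_p$-ball has the minimal radius been determined up to a factor $1+o(1)$ in the range of small codimensions. We do this here. The constants turn out to be those of a Gaussian random subspace.

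\subsection{Minimal sections, random sections and widths}

Let $K\subset\IR^m$ be a symmetric convex body with norm $\|\cdot\|_K$ and support function $h_K(y)=\max_{x\in K}\ip xy$. For a subspace $E$ and $n\in\IN$ we put
\[
\rad(K,E):=\max_{x\in K\cap E}\|x\|_2,\qquad
\rad(K,n):=\inf_{\operatorname{codim}E\le n}\rad(K,E).
\]
The second quantity is the Gelfand width of $K$ in $\ell_2^m$. If $E$ is the kernel of a measurement matrix, then $2\,\rad(K,E)$ is the largest distance between two vectors of $K$ which produce the same data. We write $G_{n,m}$ for an $n\times m$ matrix with independent standard Gaussian entries and abbreviate $\rad(K,G_{n,m}):=\rad(K,\ker G_{n,m})$.

By the Hahn--Banach theorem,
\begin{equation}\label{eq:duality}
\rad(K,E)=\max_{\|x\|_2\le 1}\ \min_{y\in x+E^\perp}h_K(y).
\end{equation}
Hence $\rad(K,n)$ is also the Kolmogorov width $d_n$ of the Euclidean ball in the norm $h_K$.

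Throughout, $1\le p<2$ and $q\in(2,\infty]$ is given by $\frac1p+\frac1q=1$. For the unit ball $\IB_p^m$ of $\ell_p^m$ and $n<m$, the results quoted above read
\begin{equation}\label{eq:KGG}
\rad(\IB_p^m,n)\asymp_p
\begin{cases}
\min\{1,\,m^{1/q}/\sqrt n\}&:\ 1<p<2,\\[2pt]
\min\{1,\,\sqrt{\log({\rm e}m/n)/n}\}&:\ p=1.
\end{cases}
\end{equation}
Here $\lesssim$ and $\asymp$ denote one-sided and two-sided estimates with constants depending only on the parameters in the subscript.

\subsection{Sharp asymptotics for minimal sections -- main results}

Limits are taken along sequences with $n\to\infty$. The exponent $p$ is fixed, while the dimension and the body may vary. We write $a\sim b$ if $a/b\to1$, in probability when random quantities are involved. We denote a standard Gaussian variable by $g$ and put $\gamma_q:=(\IE|g|^q)^{1/q}$.

\begin{thmalpha}\label{thm:lp}
Let $1<p<2$. If $n/m\to0$ and $n/m^{2/q}\to\infty$, then
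\[
\rad(\IB_p^m,n)\sim\rad(\IB_p^m,G_{n,m})\sim\gamma_q\,\frac{m^{1/q}}{\sqrt n}.
\]
If $n/m\to\delta\in(0,1)$, then, with constants $c,C\in(0,\infty)$ depending only on $p$,
\[
1-C\exp\big(-c\,\delta^{-2/(q-2)}\big)-o(1)\le\frac{\rad(\IB_p^m,n)}{\gamma_q\,m^{1/q}/\sqrt n}\le 1+o(1).
\]
\end{thmalpha}

By \eqref{eq:KGG}, the condition $n/m^{2/q}\to\infty$ only says that the minimal radius tends to zero. For example, $d_n(\IB_2^m,\ell_4^m)\sim(3m)^{1/4}/\sqrt n$ whenever $\sqrt m\ll n\ll m$. The next result identifies the constant in the theorem of Garnaev and Gluskin.

\begin{thmalpha}\label{thm:l1}
If $m/n\to\infty$ and $\log m\sim\log n$, then
\[
\rad(\IB_1^m,n)\sim\rad(\IB_1^m,G_{n,m})\sim\sqrt{\frac{2\log(m/n)}{n}}.
\]
\end{thmalpha}

The method also applies to matrices. Let $\IB(S_p^k)$ be the set of real $k\times k$ matrices whose singular values have $\ell_p$-norm at most one. Radii are measured in the Frobenius norm, and their order was found by Carl and Defant \cite{CD97}, see also \cite{HPV21}. Let $\kappa_q$ be the $L_q$-norm of a variable with the semicircle distribution on $[-2,2]$. For $p>1$ put
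\[
\delta_p:=\frac{2^{3-q}\,\kappa_q^q}{q(q-1)}.
\]

\begin{thmalpha}\label{thm:schatten}
Let $1\le p<2$ and $n/k^{1+2/q}\to\infty$. Assume that $\limsup n/k^2<\delta_p$ if $p>1$, and that $n/k^2\to0$ if $p=1$. Then
\[
\rad(\IB(S_p^k),n)\sim\rad(\IB(S_p^k),G_{n,k^2})\sim\kappa_q\,\frac{k^{1/2+1/q}}{\sqrt n}.
\]
\end{thmalpha}

For the nuclear norm this gives $2\sqrt{k/n}$ in the whole range $k\ll n\ll k^2$. For $p>1$ the formula is exact even for proportional codimension. We have $\delta_{4/3}=\frac1{12}$, and $\delta_p\to1$ as $p\to2$.

The first part of Theorem~\ref{thm:lp} does not depend on the symmetries of the ball. Let $q<\infty$ and let $\omega$ be a probability measure on the sphere $\IS^{m-1}$ whose support spans $\IR^m$. The \emph{$L_q$-zonoid} $K$ generated by $\omega$ is defined by
\[
h_K(y)=\Big(\int|\ip yu|^q\dd\omega(u)\Big)^{1/q}.
\]
Up to dilation, every body whose dual norm embeds isometrically into $L_q$ is of this form. We associate with it the parameters
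\begin{equation}\label{eq:beta-nu}
\beta:=\max_{\|y\|_2=1}\int\ip yu^2\dd\omega(u),\qquad
\nu:=\max_{u\in\operatorname{supp}\omega}\|u\|_K.
\end{equation}

\begin{thmalpha}\label{thm:zonoid}
Let $2<q<\infty$. For every sequence of $L_q$-zonoids with $n\beta\to0$ and $\nu/\sqrt n\to0$,
\[
\rad(K,n)\sim\rad(K,G_{n,m})\sim\frac{\gamma_q}{\sqrt n}.
\]
\end{thmalpha}

In all four theorems the upper bounds are standard consequences of Gordon's version \cite{Gor88} of the low $M^*$-estimate. What is new are the lower bounds, which hold for every subspace.

\begin{remark}
If $E$ has codimension $n$, then some coordinate vector is within $\sqrt{n/m}$ of $E$. Projecting it onto $E$ gives the lower bound in the first part of Theorem~\ref{thm:lp} with $1$ in place of $\gamma_q$. Second moment arguments of this kind underlie Gluskin's averaging method \cite{G81} and its recent developments \cite{Mal25,MR25}. Vectors with one dominant coordinate cannot give more. Indeed, let $E$ be the kernel of an $n\times m$ matrix formed from mutually unbiased bases \cite{CCKS97}. Then $\|x\|_\infty\le n^{-1/2}\|x\|_1\le m^{1/q}/\sqrt n$ for all $x\in\IB_p^m\cap E$.
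\end{remark}

Our proof works with the right-hand side of \eqref{eq:duality}. Roughly speaking, it shows that increasing $\|x\|_2^2$ by $nt$ can be made at least as costly as adding Gaussian noise of variance $t$ to $y$. We obtain this from a maximum principle for a convex test function evolving under the heat flow. The touching argument is modelled on the theory of viscosity solutions \cite{CIL92}. Orthogonal increments guided by a Hessian or by a parabolic equation are used for random Hamiltonians by Subag \cite{Sub21}, Montanari \cite{Mon18} and Jekel, Sandhu and Shi \cite{JSS24}. In our setting the subspace is arbitrary, so no random matrix theory is available for it. A trace inequality supplies the direction of the increment instead, and the pigeonhole principle supplies its length.

\subsection{Optimal information for ellipsoids and Sobolev classes -- discussion}

Let $1<p<2$ and $\sigma_1\ge\dots\ge\sigma_m>0$, and consider the $\ell_p$-ellipsoid
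\[
\cEpm:=\{x\in\IR^m:\|(x_j/\sigma_j)_{j=1}^m\|_p\le1\}.
\]
The body $\|\sigma\|_q^{-1}\cEpm$ is the $L_q$-zonoid generated by the weights $\sigma_j^q/\|\sigma\|_q^q$ on the coordinate vectors. For it,
\begin{equation}\label{eq:ellipsoid-parameters}
\beta=\sigma_1^q/\|\sigma\|_q^q\qquad\text{and}\qquad\nu=\|\sigma\|_q/\sigma_m.
\end{equation}
Theorem~\ref{thm:zonoid} thus shows that Gaussian information is asymptotically optimal as long as no semiaxis is too long or too short. For general semiaxes one can measure the longest directions exactly, ignore the shortest ones and use Gaussian information in between. The following corollary says that this strategy is essentially optimal. We put $\sigma_{m+1}:=0$ and $\Sigma(k,l):=(\sum_{k<j\le l}\sigma_j^q)^{1/q}$.

\begin{corollary}\label{cor:ellipsoid}
Let $1<p<2$. If $0\le k\le n-2$ and $k\le l\le m$, then
\[
\rad(\cEpm,n)\le\max\Big\{\sigma_{l+1},\ \frac{\gamma_q\,\Sigma(k,l)}{\sqrt{n-k-1}}\Big\}.
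\]
For every $\eps\in(0,1)$ there is $C=C(p,\eps)\in\IN$ such that, whenever $Cn\le k<l\le m$,
\[
\rad(\cEpm,n)\ge\min\Big\{\frac{\sigma_l}{C},\ (1-\eps)\frac{\gamma_q\,\Sigma(k,l)}{\sqrt n}\Big\}.
\]
In particular, let $\Phi_n:=\max_{n<l\le m}\min\{\sigma_l,\Sigma(n,l)/\sqrt n\}$, with $\Phi_n:=0$ for $n\ge m$. Then, for $n\ge2$ and $C=C(p,\frac12)$,
\[
\rad(\cEpm,2n)\lesssim_p\Phi_n\qquad\text{and}\qquad\Phi_{Cn}\lesssim_p\rad(\cEpm,n).
\]
\end{corollary}

Note that $\rad(\cEpm,n)$ is the $(n+1)$-st Gelfand number of the diagonal operator $D_\sigma\colon\ell_p^m\to\ell_2^m$. The results of Linde \cite{Lin85} and Buchmann collected in the appendix of \cite{HPS} describe these numbers on the Lorentz scale and omit the critical decay $\sigma_j=j^{-1/q}$. At this decay Gaussian information is useless if $m$ is large enough \cite{GLTV}. For optimal information we obtain exact asymptotics.

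\begin{corollary}\label{cor:critical}
Let $1<p<2$, $\sigma_j=j^{-1/q}$ and $m\ge n^{q/2}$. Then
\[
\rad(\cEpm,n)\sim\gamma_q\Big(\frac q2-1\Big)^{1/q}\,\frac{(\log n)^{1/q}}{\sqrt n}.
\]
\end{corollary}

Theorem~\ref{thm:zonoid} can be applied to function classes without discretization, so no constant is lost. Let $W$ be the unit ball of the Sobolev space $H^{D/2}$ on $\IT^D=\IR^D/\IZ^D$. It consists of the real functions whose Fourier coefficients $(c_k)$ satisfy $\sum_{k\in\IZ^D}(1+\|k\|_2^2)^{D/2}|c_k|^2\le1$. Let $v_D$ be the volume of $\IB_2^D$.

\begin{corollary}\label{cor:sobolev}
For $2<q<\infty$ and $D\in\IN$,
\[
d_n\big(W,L_q(\IT^D)\big)\sim\gamma_q\sqrt{v_D\Big(\frac q2-1\Big)\frac{\log n}{n}}.
\]
\end{corollary}

Our results have two limitations. The proof of Theorem~\ref{thm:l1} needs many more scales than $\log(m/n)$, and only about $\log n$ are available. It therefore does not give the sharp constant for, say, $m=n^2$. The error term in the second part of Theorem~\ref{thm:lp} comes from truncating the Gaussian distribution, and it is absent from Theorem~\ref{thm:schatten} because the semicircle distribution has bounded support. We expect that both can be removed.

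\begin{conj}
Theorem~\ref{thm:l1} holds whenever $m/n\to\infty$ and $\log m=o(n)$. For $1<p<2$, the asymptotic equality of Theorem~\ref{thm:lp} also holds if $n/m\to\delta$ and $\delta>0$ is small enough in terms of $p$.
\end{conj}

\subsection*{Organization of the paper}

Section~\ref{sec:upper} contains the upper bounds. The maximum principle is proved in Section~\ref{sec:max}. We deduce Theorems~\ref{thm:lp}, \ref{thm:schatten} and \ref{thm:zonoid} from it in Section~\ref{sec:Lq}, and Theorem~\ref{thm:l1} in Section~\ref{sec:l1}. The three corollaries are proved in the Appendix.

\section{An upper bound via Gordon's theorem}\label{sec:upper}

From now on $G$ is a standard Gaussian vector in the ambient space, and $\ell_*(T):=\IE\max_{x\in T}\ip Gx$ for a compact set $T$. Let $\mu_n$ be the expected Euclidean norm of a standard Gaussian vector in $\IR^n$. It satisfies $\sqrt{n-1}\le\mu_n\le\sqrt n$. Gordon \cite{Gor88} proved that
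\[
\IE\min_{x\in T}\|G_{n,m}x\|_2\ge\mu_n-\ell_*(T)
\]
for every non-empty closed $T\subset\IS^{m-1}$, see also \cite[Theorem 3.2]{CRPW12}. The minimum is a $1$-Lipschitz function of $G_{n,m}$. Gaussian concentration, with $T=r^{-1}K\cap\IS^{m-1}$, therefore gives the following.

\begin{lemma}\label{lem:gordon}
Let $K\subset\IR^m$ be a symmetric convex body and $r>0$. If $\ell_*(K\cap r\IB_2^m)<r\mu_n$, then
\[
\IP\big[\rad(K,G_{n,m})\ge r\big]\le\exp\Big(-\tfrac12\big(\mu_n-r^{-1}\ell_*(K\cap r\IB_2^m)\big)^2\Big).
\]
In particular, $\rad(K,n)\le\ell_*(K)/\mu_n$. For fixed $\eps>0$, the bound $\rad(K,G_{n,m})\le(1+\eps)\ell_*(K)/\sqrt n$ holds with probability tending to one.
\end{lemma}

For an $L_q$-zonoid, Jensen's inequality gives $\ell_*(K)\le\gamma_q$. Since $m^{-1/q}\IB_p^m$ is such a body, the upper bounds in Theorems~\ref{thm:lp} and \ref{thm:zonoid} follow.

For matrices we use the quarter-circle law with convergence of all moments (see, e.g., \cite[Chapter 3]{BS10}). Let $s_j(G)$ be the singular values of a $k\times k$ Gaussian matrix and let $\zeta$ have the semicircle distribution on $[-2,2]$. Then
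\begin{equation}\label{eq:quarter}
\frac1k\,\IE\sum_{j=1}^k\varphi\big(s_j(G)/\sqrt k\big)\to\IE\varphi(\zeta)\qquad(k\to\infty)
\end{equation}
for every even continuous $\varphi$ of polynomial growth. Together with the bound $\IE\max_js_j(G)\le2\sqrt k$, this yields $\ell_*(\IB(S_p^k))\le(\kappa_q+o(1))k^{1/2+1/q}$ and thus the upper bound in Theorem~\ref{thm:schatten}.

For Theorem~\ref{thm:l1} let $\tau:=\sqrt{2\log(m/n)}$. If $x\in\IB_1^m\cap r\IB_2^m$, then
\[
\ip Gx\le\tau+r\Big(\sum_{j=1}^m(|G_j|-\tau)_+^2\Big)^{1/2}.
\]
Since $\IE(|g|-\tau)_+^2\le2\tau^{-3}{\rm e}^{-\tau^2/2}$, we get $r^{-1}\ell_*(\IB_1^m\cap r\IB_2^m)\le\tau/r+\sqrt{2n/\tau^3}$. As $\tau\to\infty$, Lemma~\ref{lem:gordon} with $r=(1+\eps)\tau/\sqrt n$ gives the upper bound.

Since $\rad(K,n)\le\rad(K,G_{n,m})$, it remains in each case to bound $\rad(K,n)$ from below.

\section{A lower bound via a maximum principle}\label{sec:max}

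In this section we fix a symmetric convex body $K\subset\IR^m$ and numbers $R>0$, $M\ge1$ and $0<\eta\le\frac1{10}$. A \emph{test function} is an even function $f\in C^2(\IR^m)$ with positive definite Hessian such that
\begin{equation}\label{eq:test}
f(y)\le\frac{h_K(y)^2}{2R^2}\ \ \text{ if }h_K(y)\le R,\qquad\IE f(G)>\frac12,\qquad\Delta f\le M.
\end{equation}
Its heat flow is $U_t(b):=\IE f(b+\sqrt t\,G)$, $t\ge0$. Each $U_t$ is even and convex. The Hessian
\[
H_{t,b}:=\nabla^2U_t(b)=\IE\,\nabla^2f(b+\sqrt t\,G)
\]
is positive definite and continuous in $(t,b)$, and
\begin{equation}\label{eq:heat}
0\le\partial_tU_t(b)=\tfrac12\tr H_{t,b}\le\tfrac12M.
\end{equation}
We denote the remainder of the first order Taylor expansion by
\[
B_{t,b}(d):=U_t(b+d)-U_t(b)-\ip{\nabla U_t(b)}{d}.
\]

\subsection{The maximum principle}

\begin{proposition}\label{pro:max}
Let $f$ be a test function, let $N>0$, and let $E$ be a subspace with $\rad(K,E)<R/\sqrt{(1+2\eta)N}$. Then there exist $t\in(0,1]$, $b\in\IR^m$, $x\in E$ and $s\in[1,M]$ with $\tr H_{t,b}\ge s$ and the following property. For every unit vector $z\in E\cap x^\perp$ and every $0<\eps\le\sqrt{\eta^3N/M}$, there is $d\in\IR^m$ with
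\[
h_K(d)\le2R,\qquad|\ip dz|=\eps,\qquad B_{t,b}(d)\le(1+\eta)\frac{s\eps^2}{2N}.
\]
\end{proposition}

\begin{proof}
For $x\in E$ let $\mathcal C_x:=\{y\in x+E^\perp:h_K(y)\le R\}$. On the compact set
\[
\Omega:=\{(x,t)\in E\times[0,1]:\|x\|_2^2\le(1+2\eta)N\}
\]
we consider the function
\[
V(x,t):=\min_{y\in\mathcal C_x}U_t(y).
\]
By \eqref{eq:duality}, the coset $x+E^\perp$ contains a vector $y$ with $h_K(y)\le\rad(K,E)\|x\|_2$. Hence $\mathcal C_x$ is non-empty for all $x$ in a ball of $E$ of radius larger than $\sqrt{(1+2\eta)N}$. On that ball $V(\cdot,t)$ is finite and convex, and by \eqref{eq:heat} it is uniformly Lipschitz in $t$. Thus $V$ is continuous on $\Omega$. Using the same vector $y$, we get from \eqref{eq:test} and \eqref{eq:heat} that
\begin{equation}\label{eq:V-upper}
V(x,t)\le\frac{\|x\|_2^2}{2N}+\frac{Mt}2\qquad\text{on }\Omega.
\end{equation}

Put $\phi(\tau):=\tau+M\eta^{-2}(\tau-1)_+^2$, and let $(x,t)$ be a point where
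\[
\Theta(x,t):=V(x,t)-\tfrac12\phi\big(t+\|x\|_2^2/N\big)
\]
attains its maximum over $\Omega$. Write $\tau:=t+\|x\|_2^2/N$ and $s:=\phi'(\tau)\ge1$. Since $U_1$ is even and convex, $\Theta(0,1)=\IE f(G)-\frac12>0$. With \eqref{eq:V-upper} we obtain
\[
0<2\Theta(x,t)\le(M-1)t-M\eta^{-2}(\tau-1)_+^2.
\]
Consequently $t>0$ and $\tau<1+\eta$.

We first vary the time. For $0<h<t$ let $b_h\in\mathcal C_x$ be a minimizer for $V(x,t-h)$. By maximality,
\[
U_t(b_h)-U_{t-h}(b_h)\ge V(x,t)-V(x,t-h)\ge\tfrac12\big(\phi(\tau)-\phi(\tau-h)\big).
\]
Along some sequence $h\to0$ the points $b_h$ converge to a point $b\in\mathcal C_x$, which is a minimizer for $V(x,t)$ by continuity. Dividing by $h$ and using \eqref{eq:heat}, we find $\tr H_{t,b}\ge s$. In particular $s\le M$.

Now we vary $x$. Let $z$ and $\eps$ be as in the statement. Then $\|x\pm\eps z\|_2^2=\|x\|_2^2+\eps^2\le(1+2\eta)N$, so $(x\pm\eps z,t)\in\Omega$. Let $b+d^\pm$ be minimizers for $V(x\pm\eps z,t)$. We have $h_K(d^\pm)\le2R$ and $d^\pm\in\pm\eps z+E^\perp$, whence $\ip{d^\pm}z=\pm\eps$. The point $b+\frac12(d^++d^-)$ belongs to the convex set $\mathcal C_x$, on which $b$ minimizes $U_t$. Therefore $\ip{\nabla U_t(b)}{d^++d^-}\ge0$. Using maximality once more, we arrive at
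\begin{align*}
B_{t,b}(d^+)+B_{t,b}(d^-)
&\le V(x+\eps z,t)+V(x-\eps z,t)-2V(x,t)\\
&\le\phi(\tau+\eps^2/N)-\phi(\tau)\\
&\le\frac{s\eps^2}N+\frac{M\eps^4}{\eta^2N^2}\le(1+\eta)\frac{s\eps^2}N.
\end{align*}
One of the vectors $d^+$ and $d^-$ has the required properties.
\end{proof}

\subsection{The choice of a direction}

Let $\cU$ be a set of unit vectors. We consider two conditions on a positive definite matrix $H$ with operator norm $\|H\|$.
\begin{itemize}
\item[(H1)] $\|H\|\le\eta^2/(n+1)$, and $H$ is a finite non-negative combination of matrices $uu^{\mathsf T}$ with $u\in\cU$.
\item[(H2)] $\|H\|\le(1-2\eta)/(n+1)$, and $\cU$ contains orthonormal eigenvectors of $H$ whose eigenvalues sum to at least $\tr H-\eta$.
\end{itemize}

\begin{lemma}\label{lem:direction}
Let $H$ satisfy $\tr H\ge1$ and one of {\rm(H1)} and {\rm(H2)}. Then every subspace $E'$ of codimension at most $n+1$ contains a unit vector of the form $z=\lambda u+Hw$, where
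\[
u\in\cU,\qquad|\lambda|\le2,\qquad\ip{Hw}w\le\frac{n+1}{(1-\eta)^2\tr H}.
\]
\end{lemma}

\begin{proof}
In both cases $m\ge\tr H/\|H\|>n+1$, so we may assume that the codimension equals $n+1$.

Assume (H1) and write $H=\sum_j\theta_ju_ju_j^{\mathsf T}$, so that $\sum_j\theta_j=\tr H$. Let $A$ be an $(n+1)\times m$ matrix with kernel $E'$ and put $\Gamma:=AHA^{\mathsf T}$. Since
\[
\sum_j\theta_j\ip{\Gamma^{-1}Au_j}{Au_j}=\tr(\Gamma^{-1}\Gamma)=n+1,
\]
some $u=u_j$ satisfies $\ip{\Gamma^{-1}Au}{Au}\le(n+1)/\tr H$. For $w:=-A^{\mathsf T}\Gamma^{-1}Au$ we have $u+Hw\in E'$ and $\ip{Hw}w=\ip{\Gamma^{-1}Au}{Au}$. Moreover, $\|Hw\|_2^2\le\|H\|\ip{Hw}w\le\eta^2$. Hence $\|u+Hw\|_2\ge1-\eta$, and it remains to normalize.

Assume (H2). Let $u_j$ be the given eigenvectors and $\theta_j$ their eigenvalues. Then $S:=\sum_j\theta_j\ge(1-\eta)\tr H$, so the numbers $\pi_j:=(n+1)\theta_j/S$ lie in $(0,1)$. We work in the span $X$ of the $u_j$, using them as a basis. Let $C$ be the diagonal operator with entries $c_j:=\sqrt{\pi_j/(1-\pi_j)}$, and let $P$ be the orthogonal projection in $X$ with kernel $C^{-1}(E'\cap X)$. Since $\tr P\le n+1=\sum_j\pi_j$, there is an index $i$ with $P_{ii}\le\pi_i$. The vector $z:=C(u_i-Pu_i)$ lies in $E'$ and has $z_i=c_i(1-P_{ii})>0$. Furthermore,
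\[
\sum_{j\ne i}z_j^2\Big(\frac1{\pi_j}-1\Big)=\sum_{j\ne i}P_{ij}^2=P_{ii}(1-P_{ii})\le c_i^2(1-P_{ii})^2=z_i^2.
\]
After normalizing $z$, this means $\sum_{j\ne i}z_j^2/\pi_j\le1$. Thus $z=z_iu_i+Hw$ with $w:=\sum_{j\ne i}z_ju_j/\theta_j$, and $\ip{Hw}w\le(n+1)/S$.
\end{proof}

Combining the two results, we obtain the statement from which all lower bounds will be derived.

\begin{proposition}\label{pro:key}
Let $f$ be a test function and $\nu>0$. Suppose that every $H_{t,b}$ satisfies {\rm(H1)} or {\rm(H2)} with $\cU=\nu K\cap\IS^{m-1}$, and that
\begin{equation}\label{eq:too-small}
\rad(K,n)<(1-\eta)^4\frac R{\sqrt{n+1}}.
\end{equation}
Put $\xi_-:=4R\nu/(\eta\sqrt n)$ and $\xi_+:=\sqrt{\eta^3/M}$. Then there exist $t\in(0,1]$, $a,b\in\IR^m$ and $s\in[1,M]$ with $\ip{H_{t,b}\,a}a\le s$ such that, for every $\xi\in[\xi_-,\xi_+]$, there is $d\in\IR^m$ with
\begin{equation}\label{eq:key}
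h_K(d)\le2R,\qquad|\ip{H_{t,b}\,a}d|\ge s\xi,\qquad B_{t,b}(d)\le(1-\eta)\frac{s\xi^2}2.
\end{equation}
\end{proposition}

\begin{proof}
Let $n_1:=(n+1)/(1-\eta)^2$ and $N:=(1+\eta)(1-\eta)^{-3}n_1$. Then $(1+2\eta)N\le(1-\eta)^{-8}(n+1)$. By \eqref{eq:too-small}, Proposition~\ref{pro:max} applies to some $E$ of codimension at most $n$ and yields $t,b,x,s$. Lemma~\ref{lem:direction}, applied to $H=H_{t,b}$ and $E'=E\cap x^\perp$, gives $z=\lambda u+Hw$ with $\ip{Hw}w\le n_1/s$. We put $a:=sw/\sqrt{n_1}$, so that $\ip{Ha}a\le s$.

Given $\xi\in[\xi_-,\xi_+]$, let $\eps:=\xi\sqrt{n_1}/(1-\eta)$. Then $(1+\eta)\eps^2/N=(1-\eta)\xi^2$. Hence $\eps$ is admissible in Proposition~\ref{pro:max}, and the resulting $d$ satisfies the first and the third inequality in \eqref{eq:key}. Since $u\in\nu K$, we have $|\lambda\ip ud|\le4R\nu\le\eta\eps$. Thus $|\ip{Hw}d|\ge(1-\eta)\eps$, which is the second inequality.
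\end{proof}

If $B_{t,b}(d)$ were equal to $\frac12\ip{H_{t,b}\,d}d$, then \eqref{eq:key} would contradict the Cauchy--Schwarz inequality. However, $d$ may have large entries. We will get around this by using that the same vector $a$ serves for all scales $\xi$.

\section{Zonoids and Schatten classes -- the choice of a scale}\label{sec:Lq}

\subsection{Averages of smooth functions}

We treat two settings together. In each, a linear map $y\mapsto\hat y$ sends $\IR^m$ into a space $\cA$ equipped with an average $\av$. For $Y\in\cA$ and $1\le\rho\le\infty$ we write $|Y|_\rho:=(\av|Y|^\rho)^{1/\rho}$, with the usual meaning for $\rho=\infty$. These norms increase with $\rho$. The body $K$ is defined by $h_K(y)=|\hat y|_q$.
\begin{itemize}
\item[(I)] \emph{Zonoids.} Here $\cA=L_\infty(\omega)$, the average is the integral with respect to $\omega$, and $\hat y(u)=\ip yu$. The numbers $\beta$ and $\nu$ are given by \eqref{eq:beta-nu}, and $\zeta$ denotes a standard Gaussian variable.
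\item[(II)] \emph{Matrices.} Here $\IR^m=\IR^{k\times k}$, the space $\cA$ consists of the real symmetric $2k\times2k$ matrices, $\av=\frac1{2k}\tr$, and
\[
\hat y=\frac1{\sqrt k}\begin{pmatrix}0&y\\y^{\mathsf T}&0\end{pmatrix}.
\]
Then $K=k^{-1/2-1/q}\,\IB(S_p^k)$. We put $\beta:=k^{-2}$ and $\nu:=\sqrt2\,k^{1/2+1/q}$, so that $\nu K$ contains all matrices of Frobenius norm one and rank at most two. The variable $\zeta$ has the semicircle distribution on $[-2,2]$.
\end{itemize}
In both settings, with $e_1,\dots,e_m$ the standard basis,
\begin{equation}\label{eq:L2}
|\hat y|_2^2\le\beta\|y\|_2^2\qquad\text{and}\qquad\sum_{j=1}^m|\hat e_j|_2^2=1.
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $\varphi\in C^\infty(\IR)$ be even with $\varphi(0)=0$, and let $\varphi''$ be positive and constant outside a compact set. Put $F(X):=\av\varphi(X)$ for $X\in\cA$. Then
\begin{equation}\label{eq:second}
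\min\varphi''\,|Y|_2^2\le F''(X)[Y,Y]\le\max\varphi''\,|Y|_2^2.
\end{equation}
Moreover, there is $\Lambda$ depending only on $\varphi$ such that, for $j\in\{2,3\}$ and $\frac1{\rho_1}+\dots+\frac1{\rho_j}=1$,
\begin{equation}\label{eq:holder}
\big|F^{(j)}(X)[Y_1,\dots,Y_j]\big|\le\Lambda\,|Y_1|_{\rho_1}\cdots|Y_j|_{\rho_j}.
\end{equation}
\end{lemma}

\begin{proof}
In setting (I) one differentiates under the integral and uses H\"older's inequality.

In setting (II), recall that $X\mapsto\tr\psi(X)$ is convex whenever $\psi$ is convex. Applying this to $\varphi(v)-\frac12(\min\varphi'')v^2$ and to $\frac12(\max\varphi'')v^2-\varphi(v)$ gives \eqref{eq:second}. Let $c$ be the value of $\varphi''$ near infinity. By Fourier inversion for $\varphi''-c$, there is a Schwartz function $h$ with
\[
\varphi(v)=\frac{cv^2}2+\int_\IR h(u)\,\frac{1-\cos(uv)}{u^2}\dd u.
\]
By Duhamel's formula, the $j$-th derivative of $X\mapsto{\rm e}^{{\rm i}uX}$ in the directions $Y_1,\dots,Y_j$ is $({\rm i}u)^j$ times an average of products $V_0Y_{\pi(1)}V_1\cdots Y_{\pi(j)}V_j$. Here $\pi$ is a permutation and the $V_i$ are unitary. H\"older's inequality for Schatten norms now gives \eqref{eq:holder} with $\Lambda=c+\int|h(u)|(1+|u|)\dd u$.
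\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{pro:Lq}
Fix a finite $\rho$ with $2<\rho\le q$, and fix $R,T>0$ with
\[
R^\rho<\IE\big[|\zeta|^\rho\,\mathbf 1_{\{|\zeta|\le T\}}\big].
\]
Consider a sequence of bodies in one of the two settings such that
\[
\frac\nu{\sqrt n}\to0\qquad\text{and}\qquad\limsup n\beta<\frac{2R^\rho}{\rho(\rho-1)T^{\rho-2}}.
\]
In setting {\rm(I)} assume in addition that $n\beta\to0$ or that each $\omega$ is supported on an orthonormal basis. Then $\liminf\sqrt n\,\rad(K,n)\ge R$.
\end{proposition}

\begin{proof}
\emph{Step 1: the test function.} Let $\chi\colon\IR\to[0,1]$ be smooth and even, with compact support in $[-T,T]\setminus\{0\}$. Define $\varphi_0$ by
\[
\varphi_0''(v)=\rho(\rho-1)|v|^{\rho-2}\chi(v),\qquad\varphi_0(0)=\varphi_0'(0)=0.
\]
Then $0\le\varphi_0(v)\le|v|^\rho$. As $\chi$ increases to the indicator of $\{0<|v|<T\}$, the function $\varphi_0$ increases to $|v|^\rho$ on $[-T,T]$. We may therefore fix $\chi$ with $\IE\varphi_0(\zeta)>R^\rho$. For sufficiently small $c_0>0$, the function
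\[
\varphi(v):=\frac{\varphi_0(v)+c_0v^2}{2(R^\rho+c_0R^2)}
\]
satisfies $\IE\varphi(\zeta)>\frac12$ and $\limsup n\beta\max\varphi''<1$. Let $F$ be as in Lemma~\ref{lem:smooth}, and put $f(y):=F(\hat y)$ and $M:=\max\{1,\max\varphi''\}$.

If $h_K(y)=\lambda R$ with $\lambda\le1$, then $|\hat y|_2\le|\hat y|_\rho\le\lambda R$ and so $f(y)\le\lambda^2/2$. In setting (I) we have $\IE f(G)=\IE\varphi(\zeta)$. In setting (II) the assumptions force $k\to\infty$, and $\IE f(G)\to\IE\varphi(\zeta)$ by \eqref{eq:quarter}. By \eqref{eq:L2} and \eqref{eq:second}, the Hessian of $f$ is positive definite and $\Delta f\le M$. Thus $f$ is a test function for large $n$.

\emph{Step 2: the Hessians.} Let $\eta\le\frac1{10}$ be so small that $\limsup n\beta\max\varphi''<1-2\eta$. We claim that, for large $n$, every $H=H_{t,b}$ satisfies (H1) or (H2). The bounds on the norm follow from $\|H\|\le\beta\max\varphi''$. In setting (I),
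\[
H=\int\IE\varphi''\big(\ip bu+\sqrt t\,g\big)\,uu^{\mathsf T}\dd\omega(u).
\]
If $n\beta\to0$, then (H1) follows from Carath\'eodory's theorem. If $\omega$ is supported on an orthonormal basis, then this basis diagonalizes $H$ and (H2) holds.

In setting (II), the function $U_t$ and the body $K$ are invariant under multiplication by orthogonal matrices from either side. So we may assume that $b$ is diagonal. For a diagonal matrix $S$ of signs, the isometry $y\mapsto SyS$ preserves $U_t$ and fixes $b$, and hence commutes with $H$. The joint eigenspaces of these isometries are the space of diagonal matrices and, for $i<j$, the planes spanned by the matrix units in the positions $(i,j)$ and $(j,i)$. Each of them is invariant under $H$. Therefore $H$ has an orthonormal eigenbasis in which all but $k$ elements have rank at most two. The remaining eigenvalues sum to at most $k\beta M=M/k$, which is at most $\eta$ for large $n$. This gives (H2).

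\emph{Step 3: the scale.} Let $n$ be large and suppose that \eqref{eq:too-small} holds. Take $t,a,b,s$ from Proposition~\ref{pro:key}. Define, for $Y\in\cA$,
\[
\Psi(Y):=\IE F(\hat b+\sqrt t\,\hat G+Y),\qquad B(Y):=\Psi(Y)-\Psi(0)-\Psi'(0)[Y],
\]
and let $Q:=\Psi''(0)$. The function $\Psi$ inherits \eqref{eq:second} and \eqref{eq:holder}. With $A:=\hat a$ we have
\[
Q[A,A]\le s,\qquad\ip{H_{t,b}\,a}d=Q[A,\hat d\,],\qquad B_{t,b}(d)=B(\hat d\,).
\]
In the rest of the proof, $C$ denotes constants depending only on $\varphi$, $\rho$ and $R$. By \eqref{eq:second} we have $|A|_2\le C$.

Let $\rho^*\in(1,2)$ be the conjugate exponent of $\rho$ and put $\alpha:=2\rho^*/(2-\rho^*)$. Let $J\ge1/\xi_+$ be an integer, independent of $n$, to be fixed at the end. Consider the $J$ scales
\[
\xi_i:=J^{-(2\alpha)^i},\qquad0\le i<J.
\]
They all lie in $[\xi_-,\xi_+]$ for large $n$, because $\xi_-\to0$. The intervals $(\xi_i^{-1/2},\xi_i^{-\alpha}]$ are disjoint. For a scale $\xi$ we split $A=A_1+A_2+A_3$, where
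\[
A_1:=A\,\mathbf 1_{\{|A|\le\xi^{-1/2}\}},\qquad
A_2:=A\,\mathbf 1_{\{\xi^{-1/2}<|A|\le\xi^{-\alpha}\}},\qquad
A_3:=A\,\mathbf 1_{\{|A|>\xi^{-\alpha}\}}.
\]
In setting (II) the indicators are spectral projections. The values of $|A_2|_2^2$ at the $J$ scales sum to at most $|A|_2^2$. Also $|A_3|_{\rho^*}^{\rho^*}\le\xi^{\alpha(2-\rho^*)}|A|_2^2$ at every scale. We can thus choose $\xi=\xi_i\le1/J$ with
\begin{equation}\label{eq:pieces}
|A_1|_\infty\le\xi^{-1/2},\qquad|A_1|_2\le C,\qquad|A_2|_2\le CJ^{-1/2},\qquad|A_3|_{\rho^*}\le C\xi^2.
\end{equation}

\emph{Step 4: the contradiction.} Take $d$ from \eqref{eq:key} for this $\xi$ and put $Y:=\hat d$. Then $|Y|_\rho\le2R$. By \eqref{eq:second} we have $B(Y)\ge\frac12\min\varphi''\,|Y|_2^2$, and so $|Y|_2\le C\xi$. From \eqref{eq:holder} and \eqref{eq:pieces} we get
\[
|Q[A_1,Y]|\ge s\xi-\Lambda|A_2|_2|Y|_2-\Lambda|A_3|_{\rho^*}|Y|_\rho\ge(s-CJ^{-1/2})\,\xi.
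\]
Since $Q$ is positive, we also get
\[
Q[A_1,A_1]\le Q[A,A]+2\Lambda|A_1|_2|A_2|_2+2\Lambda|A_1|_\rho|A_3|_{\rho^*}\le s+CJ^{-1/2}.
\]
Let $Y_0:=\pm\xi A_1$, with the sign for which $Q[Y_0,Y]\ge0$. Then $|Y_0|_\infty\le J^{-1/2}$ and $|Y_0|_2\le C\xi$. We use the convexity of $B$, and then Taylor's formula together with \eqref{eq:holder} for the exponents $(\infty,2,2)$. This gives
\begin{align*}
B(Y)&\ge B(Y_0)+B'(Y_0)[Y-Y_0]\\
&\ge Q[Y_0,Y]-\tfrac12Q[Y_0,Y_0]-\Lambda|Y_0|_\infty|Y_0|_2\big(|Y_0|_2+|Y-Y_0|_2\big)\\
&\ge\tfrac12s\xi^2-CJ^{-1/2}\xi^2.
\end{align*}
Fix $J$ so large that $CJ^{-1/2}<\eta/2$. Since $s\ge1$, the last bound contradicts \eqref{eq:key}. Hence \eqref{eq:too-small} fails for all large $n$. As $\eta$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\subsection{The proofs of Theorems \ref{thm:lp}, \ref{thm:schatten} and \ref{thm:zonoid}}

In view of Section~\ref{sec:upper}, only the lower bounds are left.

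\begin{proof}[Proof of Theorem~\ref{thm:zonoid}]
Apply Proposition~\ref{pro:Lq} with $\rho=q$, any $R<\gamma_q$ and a sufficiently large $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
The body $m^{-1/q}\IB_p^m$ is generated by the uniform measure on the standard basis, and $\beta=1/m$, $\nu=m^{1/q}$. The first part is therefore a special case of Theorem~\ref{thm:zonoid}.

For the second part let $\rho=q$ and $T:=(q(q-1)\delta)^{-1/(q-2)}$. The condition on $\beta$ in Proposition~\ref{pro:Lq} then reads $R^q>\frac12$. By the Cauchy--Schwarz inequality, there is $C_q$ depending only on $q$ with
\[
\IE\big[|g|^q\mathbf 1_{\{|g|\le T\}}\big]\ge\gamma_q^q(1-\eps),\qquad\eps:=C_q{\rm e}^{-T^2/4}.
\]
If $\eps<\frac12$, then $\gamma_q\ge1$ allows us to take $R$ arbitrarily close to $\gamma_q(1-\eps)^{1/q}\ge\gamma_q(1-\eps)$. If $\eps\ge\frac12$, the claim is trivial with $C=2C_q$.
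\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schatten}]
We use setting (II) with $T=2$. The assumption $n/k^{1+2/q}\to\infty$ says that $\nu/\sqrt n\to0$. If $p>1$, take $\rho=q$. By the definition of $\delta_p$, Proposition~\ref{pro:Lq} applies to all $R<\kappa_q$ close enough to $\kappa_q$. If $p=1$, then $n\beta\to0$, so it applies to every finite $\rho>2$ and every $R<\kappa_\rho$. It remains to note that $\kappa_\rho\to2$ as $\rho\to\infty$.
\end{proof}

\section{The cross-polytope -- the case $p=1$}\label{sec:l1}

The test function must now detect Gaussian tails of probability about $n/m$, so we need a quantitative choice of scale. The following proposition completes the proof of Theorem~\ref{thm:l1}.

\begin{proposition}\label{pro:l1}
For every $0<\eta\le\frac1{10}$ there is $L_0$ with the following property. If $L:=\log(m/n)$ satisfies $L_0\le L\le\frac{\eta^3}{50}\log n$, then
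\[
\rad(\IB_1^m,n)\ge(1-\eta)^4(1-2\eta)\sqrt{\frac{2L}{n+1}}.
\]
\end{proposition}

\begin{proof}
Throughout, $L_0$ is assumed to be large enough in terms of $\eta$. Put
\[
R:=(1-2\eta)\sqrt{2L},\qquad R_1:=(1-\eta)\sqrt{2L},\qquad\Lambda:=\sqrt L/\eta,\qquad M:={\rm e}^L/3.
\]
Let $f(y):=\sum_{j=1}^m\varphi(y_j)$, where
\[
\varphi''(v)=\frac1{3n}\min\big\{1,{\rm e}^{\Lambda(|v|-R_1)}\big\},\qquad\varphi(0)=\varphi'(0)=0.
\]
Then $\Delta f\le M$. Since $\Lambda(R_1-R)=\sqrt2L$, we have for $\|y\|_\infty\le R$ that
\[
f(y)\le\tfrac16{\rm e}^{-(\sqrt2-1)L}\|y\|_\infty^2\le\frac{\|y\|_\infty^2}{2R^2}.
\]
Moreover, $\varphi(v)\ge\frac1{6n}$ for $|v|\ge R_1+1$, so that
\[
\IE f(G)\ge\tfrac16{\rm e}^L\,\IP[|g|\ge R_1+1]\ge\exp\big(L-(1-\eta)^2L-O(\sqrt L)\big)>\tfrac12.
\]
Thus $f$ is a test function for $K=\IB_1^m$. Every $H_{t,b}$ is diagonal with entries at most $\frac1{3n}$, so (H2) holds with $\nu=1$.

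Suppose that the claim fails, and take $t,a,b,s$ from Proposition~\ref{pro:key}. The range of scales satisfies
\begin{equation}\label{eq:range}
\log(\xi_+/\xi_-)\ge\tfrac12\log n-L\ge24L/\eta^3.
\end{equation}
Let $\theta_j:=\IE\varphi''(b_j+\sqrt t\,g)$ be the diagonal entries of $H_{t,b}$, so that $\sum_j\theta_ja_j^2\le s$. As $\log\varphi''$ is $\Lambda$-Lipschitz, $\IE\varphi''(b_j+v+\sqrt t\,g)\ge\theta_j{\rm e}^{-\Lambda|v|}$. Integrating twice gives
\[
B_{t,b}(d)\ge\sum_{j=1}^m\frac{\theta_j}{\Lambda^2}\,\psi(\Lambda|d_j|),\qquad\text{where }\psi(v):={\rm e}^{-v}-1+v\ge0.
\]
For $0\le c<1$ we have
\begin{equation}\label{eq:conjugate}
\sup_{v\ge0}\big(cv-\psi(v)\big)=c+(1-c)\log(1-c)=\sum_{i\ge2}\frac{c^i}{i(i-1)}\le\frac{c^2}2(1+c).
\end{equation}

Fix $\xi\in[\xi_-,\xi_+]$, take $d$ from \eqref{eq:key} and let $I_\xi:=\{j:\Lambda\xi|a_j|>\eta/2\}$. We discard the terms with $j\in I_\xi$ and apply \eqref{eq:conjugate} with $c=\Lambda\xi|a_j|$ to the others. Using $\sum_j\theta_j|a_jd_j|\ge s\xi$ and $|d_j|\le2R$, we obtain
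\begin{align*}
(1-\eta)\frac{s\xi^2}2\ge B_{t,b}(d)
&\ge\xi\sum_{j\notin I_\xi}\theta_j|a_jd_j|-\Big(1+\frac\eta2\Big)\frac{s\xi^2}2\\
&\ge\Big(1-\frac\eta2\Big)\frac{s\xi^2}2-2R\xi\sum_{j\in I_\xi}\theta_j|a_j|.
\end{align*}
Hence, for every $\xi\in[\xi_-,\xi_+]$,
\[
\frac{\eta s}{8R}\le\frac1\xi\sum_{j\in I_\xi}\theta_j|a_j|.
\]
We integrate this inequality against $\dd\xi/\xi$. The index $j$ contributes only for $\xi>\eta/(2\Lambda|a_j|)$, and therefore
\[
\frac{\eta s}{8R}\log\frac{\xi_+}{\xi_-}\le\frac{2\Lambda}\eta\sum_{j=1}^m\theta_ja_j^2\le\frac{2\Lambda s}\eta.
\]
So $\log(\xi_+/\xi_-)\le16R\Lambda/\eta^2\le23L/\eta^3$, which contradicts \eqref{eq:range}.
\end{proof}

\section*{Appendix -- Diagonal operators and the critical Sobolev embedding}

\begin{proof}[Proof of Corollary~\ref{cor:ellipsoid}]
For the upper bound we require that $x_1=\dots=x_k=0$. We also require that the block $x'=(x_{k+1},\dots,x_l)$ lies in an optimal subspace of codimension at most $n-k$ for the corresponding ellipsoid. Let $x''$ be the remaining block and let $\|\cdot\|$ be the norm of $\cEpm$. By Lemma~\ref{lem:gordon},
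\[
\|x\|_2^2\le\frac{\gamma_q^2\,\Sigma(k,l)^2}{n-k-1}\|x'\|^2+\sigma_{l+1}^2\|x''\|^2.
\]
The bound follows, since $\|x'\|^2+\|x''\|^2\le\|x\|^2$ for $p\le2$.

We turn to the lower bound. There is $C_1=C_1(p,\eps)\ge1$ such that every $\ell_p$-ellipsoid whose semiaxes $\tau$ satisfy
\begin{equation}\label{eq:tau}
C_1n\max_j\tau_j^q\le\|\tau\|_q^q\qquad\text{and}\qquad C_1\|\tau\|_q\le\sqrt n\,\min_j\tau_j
\end{equation}
has minimal radius at least $(1-\eps)\gamma_q\|\tau\|_q/\sqrt n$. Indeed, \eqref{eq:tau} forces $n\ge C_1^2$, so by \eqref{eq:ellipsoid-parameters} a sequence of counterexamples with $C_1\to\infty$ would contradict Theorem~\ref{thm:zonoid}. We apply this to ellipsoids contained in $\cEpm$.

Let $C_1n\le k<l\le m$ and $l':=\lfloor(\sqrt n/C_1)^q\rfloor$. Since $q>2$, there is $n_0=n_0(p,\eps)$ with $l'\ge C_1n$ for all $n\ge n_0$. If $n<n_0$, then $\cEpm\supset\sigma_l\IB_p^{n+1}$ gives $\rad(\cEpm,n)\ge\sigma_l/\sqrt{n_0}$. If $n\ge n_0$ and $l>l'$, then $\cEpm$ contains $\sigma_l\IB_p^{l'}$. This ball satisfies \eqref{eq:tau}, and so $\rad(\cEpm,n)\gtrsim_{p,\eps}\sigma_l$.

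Finally, let $n\ge n_0$ and $l\le l'$. For $v\in[\sigma_l,\sigma_k]$ consider $\tau_j:=\min\{\sigma_j,v\}$, $j\le l$. The first condition in \eqref{eq:tau} holds because at least $k$ of these numbers equal $v$. The second holds for $v=\sigma_l$, and we take the largest $v$ for which it does. Either $v=\sigma_k$ and $\|\tau\|_q\ge\Sigma(k,l)$, or $\|\tau\|_q/\sqrt n=\sigma_l/C_1$. In all cases the lower bound follows for $C$ large enough.

The estimate for $\Phi_{Cn}$ is now immediate. For the other estimate we may assume $n<m$. Let $l\in\{n,\dots,m\}$ be the largest index with $\Sigma(n,l)/\sqrt n\le\sigma_l$. Then both $\Sigma(n,l)/\sqrt n$ and $\sigma_{l+1}$ are at most $\Phi_n$. It remains to apply the upper bound in codimension $2n$ with $k=n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:critical}]
In Corollary~\ref{cor:ellipsoid} take $k=\lfloor n/\log n\rfloor$ and $l=\lfloor n^{q/2}\rfloor$ for the upper bound. For the lower bound take $k=Cn$ and $l=\lfloor n^{q/2}/\log^2n\rfloor$. In both cases $\Sigma(k,l)^q\sim(\frac q2-1)\log n$. In the first case $\sigma_{l+1}\le n^{-1/2}$, and in the second $\sigma_l\ge n^{-1/2}(\log n)^{2/q}$. So for large $n$ both bounds are given by the term containing $\Sigma(k,l)$.
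\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sobolev}]
Let $\tau=(\tau_k)_{k\in\IZ^D}$ be even, non-negative and finitely supported. Let $X_\tau$ be the space of real trigonometric polynomials with spectrum in the support of $\tau$. We equip it with the Euclidean norm $(\sum_k|c_k|^2/\tau_k^2)^{1/2}$ and denote the unit ball by $W_\tau$. Evaluation at a point $\vartheta\in\IT^D$ has the form $y(\vartheta)=\|\tau\|_2\ip y{u_\vartheta}$ with a unit vector $u_\vartheta$. The distribution of $u_\vartheta$ for uniform $\vartheta$ generates an $L_q$-zonoid $K$ with $h_K(y)=\|y\|_{L_q}/\|\tau\|_2$ and
\[
\beta=\frac{\|\tau\|_\infty^2}{\|\tau\|_2^2},\qquad\nu=\max_{0\ne y\in X_\tau}\frac{\|y\|_{L_\infty}}{\|y\|_{L_q}}.
\]
By \eqref{eq:duality}, the $n$-th Kolmogorov width of $W_\tau$ in the space $(X_\tau,\|\cdot\|_{L_q})$ equals $\|\tau\|_2\,\rad(K,n)$. Put $\sigma_k:=(1+\|k\|_2^2)^{-D/4}$. Comparison with an integral shows that, for $1\le A\le B$,
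\begin{equation}\label{eq:lattice}
\sum_{A<\|k\|_2^D\le B}\sigma_k^2=v_D\log(B/A)+O(1).
\end{equation}

For the upper bound we split the frequencies into three ranges. Those with $\|k\|_2^D\le n/\log n$ span a space of dimension $o(n)$, which we include in the approximating subspace. By the inequalities of Hausdorff--Young and H\"older, those with $\|k\|_2^D>n^{q/2}$ contribute to the $L_q$-norm at most
\[
\Big(\sum_{\|k\|_2^D>n^{q/2}}\sigma_k^{2q/(q-2)}\Big)^{1/2-1/q}=O(n^{-1/2}).
\]
Let $\tau$ be the restriction of $\sigma$ to the middle range. By Lemma~\ref{lem:gordon}, the remaining $n-o(n)$ dimensions approximate $W_\tau$ with error at most $(1+o(1))\gamma_q\|\tau\|_2/\sqrt n$. Since $\|\tau\|_2^2\sim v_D(\frac q2-1)\log n$ by \eqref{eq:lattice}, the upper bound follows.

For the lower bound let $l:=\lfloor(n^{q/2}/\log n)^{1/D}\rfloor$ and
\[
\lambda_k:=\prod_{i=1}^D\big(1-|k_i|/l\big)_+,\qquad\tau_k:=\lambda_k\min\{\sigma_k,n^{-1/2}\}.
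\]
The Fej\'er operator with multipliers $\lambda_k$ is a contraction from $L_q(\IT^D)$ onto $(X_\tau,\|\cdot\|_{L_q})$, and the image of $W$ contains $W_\tau$. Hence $d_n(W,L_q(\IT^D))\ge\|\tau\|_2\,\rad(K,n)$. We have $\lambda_k\to1$ uniformly for $\|k\|_2\le l/\log n$, and $\sigma_k\le n^{-1/2}$ for $\|k\|_2^D>n$. So \eqref{eq:lattice} gives
\[
\|\tau\|_2^2\ge(1-o(1))\,v_D\Big(\frac q2-1\Big)\log n.
\]
In particular $n\beta\le\|\tau\|_2^{-2}\to0$. Nikol'skii's inequality for trigonometric polynomials (see, e.g., \cite{Tem18}) gives $\nu\lesssim_{D,q}l^{D/q}=o(\sqrt n)$. Thus $\rad(K,n)\sim\gamma_q/\sqrt n$ by Theorem~\ref{thm:zonoid}, which completes the proof.
\end{proof}

\end{document}
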